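\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathbb M}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\Ho}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\an}{\mathbf a}
\newcommand{\1}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\CD}{\mathrm{CD}}

\begin{document}
\title[Comparison theorems in arbitrary step]{Volume and distance comparison for sub-Riemannian manifolds of arbitrary step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
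The generalized curvature dimension inequality of Baudoin and Garofalo yields global volume and distance estimates on sub-Riemannian manifolds, but only in step at most two. We introduce an inequality of the same kind for every step. It holds on all Carnot groups, for all H\"ormander systems on compact manifolds, and on equiregular manifolds with controlled torsion and Ricci curvature bounded from below. We prove that it implies global forms of the distance comparison and volume doubling theorems of Nagel, Stein and Wainger, the sharp subelliptic estimate, two-sided Gaussian bounds and the Poincar\'e inequality. The constants depend only on the parameters of the inequality. A Gromov type precompactness theorem follows, together with the convergence of the spectrum.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

This paper extends to sub-Riemannian manifolds of arbitrary step the comparison theory that was built in step two by Baudoin and Garofalo \cite{BG}, by Baudoin, Bonnefont and Garofalo \cite{BBG}, and by Baudoin, Bonnefont, Garofalo and Munive \cite{BBGM}. We give a pointwise curvature condition, of the nature of a Ricci lower bound, which is satisfied by every Carnot group and every compact sub-Riemannian manifold. We then show that it controls distances, volumes and the heat kernel globally.

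The local theory is classical. Let $X_1,\dots,X_k$ be smooth vector fields on a connected Riemannian manifold $(\M,g)$ with volume $\mu$, and suppose that their brackets of length at most $s$ span every tangent space. Let $d$ be their Carnot-Carath\'eodory distance, with balls $B(x,r)$, and let $\Gamma(f)=\sum_i(X_if)^2$. We write $f_B$ for the mean of $f$ on $B$.

\begin{theorem}[Nagel-Stein-Wainger \cite{NSW}, Jerison \cite{Je}]\label{T:local}
For every compact set $\Omega\subset\M$ there are $C,r_0>0$ such that, for $x,y\in\Omega$, $r\le r_0$ and $B=B(x,r)$,
\[
d(x,y)\le Cd_g(x,y)^{1/s},\qquad \mu(B(x,2r))\le C\mu(B),\qquad \int_B|f-f_B|^2d\mu\le Cr^2\int_B\Gamma(f)\,d\mu .
\]
\end{theorem}

The uniform versions of this theorem (see \cite{KuS}, \cite{Str}, \cite{MM}) require two-sided bounds on the structure functions of a frame. For $s=1$ much less is needed, since a lower bound on the Ricci tensor suffices. The papers \cite{BG}, \cite{BBG}, \cite{BBGM} obtain the corresponding result for $s=2$, in the presence of transverse symmetries, from a generalized curvature dimension inequality. The restriction on the step cannot be avoided in that framework: it is proved in \cite[Section 6]{BBGM} that the inequality forces the step to be at most two. Grong and Thalmaier discuss the difficulties of going further in \cite[Section 5.3]{GT}.

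Some parts of the theory have since been carried to higher step. F.-Y. Wang \cite{W} and Feng and Li \cite{FL} use more general $\Gamma_2$ conditions to study gradient and entropy estimates in certain models. Chang, Chang and Lin \cite{CCL} prove Li-Yau type estimates for sums of squares under a curvature dimension hypothesis. Baudoin and Yang \cite{BY1} prove Bochner inequalities on foliations, including all Carnot groups, but their regularization estimates require step two. In \cite{BY2} they characterize the Li-Yau inequality by volume doubling and a heat semigroup gradient bound, without reference to curvature. A different approach compares volumes along geodesics \cite{BR} and reaches doubling through the measure contraction property. That property fails on the Engel group \cite{BoR}, and even on some compact manifolds of step two \cite{RZ}. We know of no earlier pointwise curvature condition that holds on all Carnot groups and implies the conclusions of Theorem \ref{T:local} with universal constants.

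We first state our results for equiregular manifolds, although equiregularity plays no role in the proofs. Let $\Ho=\Ho^1\subset\dots\subset\Ho^s=T\M$ be the flag of an equiregular sub-Riemannian manifold of dimension $n$. Choose layers $\V_j$ with $\Ho^j=\V_1\oplus\dots\oplus\V_j$. Extend the metric of $\Ho$ to a Riemannian metric $g$ by making the layers orthogonal and giving $\V_{j+1}$ the quotient norm induced by the bracket $\V_1\otimes\V_j\to\V_{j+1}$. The volume $\mu$ of $g$ is Popp's measure. Let $\nabla$ be any metric connection that preserves the layers, for instance that of Hladky \cite{Hl}. We denote its torsion by $T$ and its Ricci tensor by $\Ric$.

\begin{theorem}\label{T:geom}
Assume that $g$ is complete, that $|T|\le K$ and $|\nabla T|\le K$, and that
\[
\Ric(v,v)\ge -K|v|^2,\qquad v\in\V_j,\quad 1\le j\le s .
\]
Then the following hold, with constants depending only on $n$ and $K$.
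\begin{enumerate}
\item (Distance comparison) $d(x,y)\le C\max\{d_g(x,y),d_g(x,y)^{1/s}\}$ for all $x,y\in\M$.
\item (Volume doubling) $\mu(B(x,2r))\le Ce^{Cr}\mu(B(x,r))$ for all $x\in\M$ and $r>0$.
\item The Poincar\'e and parabolic Harnack inequalities hold on all balls of radius $r\le1$, and the heat kernel of the sub-Laplacian satisfies two-sided Gaussian bounds for $t\le1$.
\end{enumerate}
If moreover $\nabla T=0$, $T(\V_i,\V_j)\subset\V_{i+j}$, and $\Ric\ge0$ on each layer, then the factor $e^{Cr}$ can be removed, and (3) holds for all $r$ and $t$.
\end{theorem}

Here $\V_j=0$ for $j>s$. No bound on the full curvature tensor or on the injectivity radius is assumed. For $s=1$ these are the classical consequences of a Ricci lower bound. For a Sasakian manifold with its Tanaka-Webster connection the torsion hypotheses are automatic, and (1) and (2) give the Sasakian theorem of \cite{BBGM}.

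The proofs in step two start from a Li-Yau inequality. It is available because the skew part of the horizontal Hessian controls all the missing directions. In higher step that term only sees the second layer. Our remedy is to polarize the Bochner formula. The two mixed Bochner forms of the first layer and of the first $j$ layers contain the derivatives $XYf$ and $YXf$, so together they see the layer $j+1$. As they involve two different operators, we do not apply the maximum principle to them. We integrate them, and run on resolvents an iteration modelled on Kohn's proof of H\"ormander's theorem \cite{Ko}. The result is a subelliptic estimate with a poor exponent, but with the same constant at every scale, and the sharp exponents then come from scaling. As in \cite{BBGM}, distances are compared by playing a Riemannian lower bound for the heat kernel against a sub-Riemannian upper bound.

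Section 2 contains the definition and the general theorems, and Section 3 the examples. The subelliptic estimates are proved in Section 4 and turned into pointwise bounds in Section 5. Section 6 treats distances and volumes, Section 7 the Gaussian bounds, and Section 8 precompactness.

\section{The curvature dimension inequality of step $s$ and main results}

Let $\M$ be a connected smooth manifold with a smooth positive measure $\mu$. By a \emph{carr\'e du champ} we mean a form $Q(f,h)=q(df,dh)$, where $q$ is a smooth nonnegative symmetric bilinear form on $T^*\M$. We write $Q(f)=Q(f,f)$. The generator $L_Q$ is defined by $\int hL_Qf\,d\mu=-\int Q(f,h)\,d\mu$ for $h\in C_0^\infty(\M)$. For two such forms we set
\[
\Gamma_2[Q,Q'](f)=\tfrac12L_Q\big(Q'(f)\big)-Q'(f,L_Qf).
\]
This expression is bilinear in $(Q,Q')$. The forms $\Gamma_2$ and $\Gamma_2^Z$ of \cite{BG} are $\Gamma_2[\Gamma,\Gamma]$ and $\Gamma_2[\Gamma,\Gamma^Z]$.

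We fix a carr\'e du champ $\Gamma$ and assume, as in \cite{BBGM}, that $L=L_\Gamma$ is locally subelliptic. This assumption is used only through the following standard qualitative facts (see \cite{FP}, \cite{JSC}). Let $(\E,\mathcal F)$ be the closure of $\int\Gamma(f)d\mu$ on $C_0^\infty(\M)$. We also write $L$ for its generator, and $P_t=e^{tL}$. The space $\bigcap_kD(L^k)$ embeds continuously in $C^\infty(\M)$, so $P_t$ has a smooth symmetric kernel $p_t(x,y)$. The formula
\begin{equation}\label{dist}
d(x,y)=\sup\{u(x)-u(y)\mid u\in C^\infty(\M)\text{ bounded},\ \Gamma(u)\le1\}
\end{equation}
defines a length distance which induces the topology of $\M$. It coincides with the subunit distance and with the intrinsic distance of $\E$.

In place of the single vertical form $\Gamma^Z$ we take carr\'es du champ $\Gamma^{(1)}=\Gamma,\Gamma^{(2)},\dots,\Gamma^{(s)}$. We assume throughout that \emph{their sum is the carr\'e du champ of a complete Riemannian metric}. One should think of $\Gamma^{(i)}$ as the squared gradient along the brackets of length $i$. For $r>0$ let
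\begin{equation}\label{Q}
Q_{j,r}=r^2\Gamma^{(1)}+r^4\Gamma^{(2)}+\dots+r^{2j}\Gamma^{(j)},\qquad 1\le j\le s .
\end{equation}

\begin{definition}\label{D:CD}
Let $\rho,\kappa>0$, $2\le N<\infty$ and $0<R\le\infty$. We say that $\CD_s(\rho,\kappa,N,R)$ holds if, for every real $r\in(0,R]$, the forms $Q_j=Q_{j,r}$ satisfy the following inequalities for all $f\in C^\infty(\M)$. For $1\le j\le s$,
\begin{equation}\label{CD1}
\Gamma_2[Q_j,Q_s](f)\ge\frac1N(L_{Q_j}f)^2-\kappa Q_s(f).
\end{equation}
For $1\le j<s$ and all $\nu,\sigma>0$,
\begin{equation}\label{CD2}
\begin{split}
&\Gamma_2[Q_1,Q_j+\nu Q_s](f)+\Gamma_2[Q_j,Q_1+\sigma Q_s](f)\\
&\qquad\qquad\ge\rho\,Q_{j+1}(f)-\kappa\Big(\frac{Q_j(f)}{\nu}+\frac{Q_1(f)}{\sigma}+(\nu+\sigma)Q_s(f)\Big).
\end{split}
\end{equation}
\end{definition}

The number $-R^{-2}$ plays the role of the Ricci lower bound, and $R=\infty$ is the case of nonnegative curvature. For $s=1$ the definition is exactly the Bakry-\'Emery inequality $\CD(-\kappa/R^2,N)$.

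\begin{remark}
Let $s=2$ and $\Gamma^{(2)}=\Gamma^Z$. The inequality of \cite{BG} reads
\[
\Gamma_2(f)+\nu\Gamma_2^Z(f)\ge\frac1n(Lf)^2+\Big(\rho_1-\frac{\kappa_0}\nu\Big)\Gamma(f)+\rho_2\Gamma^Z(f),\qquad\nu>0 .
\]
Used with the parameters $r^2$, $r^2\nu/(1+\nu)$ and $r^2\sigma/(1+\sigma)$, it gives \eqref{CD1} and \eqref{CD2} for $j=1$, with $R^{-2}=\max(-\rho_1,0)$. A loss like the last term of \eqref{CD2} already appears in \cite{BW}. Our definition also requires \eqref{CD1} for $j=2$, which is a Ricci lower bound for the Riemannian approximations. On the other hand, it does not require the commutation $\Gamma(f,\Gamma^Z(f))=\Gamma^Z(f,\Gamma(f))$, or the a priori bounds on $P_t$, which are assumed in \cite{BBGM}. Thus in step two the two abstract frameworks differ, and both cover Sasakian manifolds and Carnot groups.
\end{remark}

\begin{theorem}\label{T:examples}
The inequality $\CD_s(\rho,\kappa,N,R)$ holds in the following cases.
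\begin{enumerate}
\item[(i)] $\Gamma(f)=\sum(X_if)^2$ on a compact manifold, where the brackets of length at most $s$ of the $X_i$ span $T\M$, and $\mu$ is any smooth positive measure. Here $R=1$.
\item[(ii)] A Carnot group of step $s$ with its Haar measure. Here $R=\infty$.
\item[(iii)] The manifolds of Theorem \ref{T:geom}, with $\rho,\kappa,N$ depending only on $n$ and $K$. Here $R=1$, and $R=\infty$ under the additional hypotheses of that theorem.
\item[(iv)] The operator $L=\partial_x^2+x^{2s-2}\Delta_\Sigma$ on $\R\times\Sigma$, where $\Sigma$ is any complete Riemannian manifold with nonnegative Ricci curvature. Here $R=\infty$, and $\rho,\kappa,N$ depend only on $s$ and $\dim\Sigma$.
\end{enumerate}
\end{theorem}

Let $d_r$ be the Riemannian distance of the carr\'e du champ $r^{-2}Q_{s,r}=\Gamma+r^2\Gamma^{(2)}+\cdots$. We write $B_r(x,\cdot)$ for its balls and put $V_r(x)=\mu(B_r(x,r))$. Directly from \eqref{Q},
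\begin{equation}\label{trivial}
Q_{s,\tau}\le(\tau/r)^{2s}Q_{s,r},\qquad d_\tau\le d_r\le(\tau/r)^{s-1}d_\tau,\qquad d_r\le d\qquad(0<r\le\tau).
\end{equation}

In the next four theorems, and in Sections 4 to 8, we assume $\CD_s(\rho,\kappa,N,R)$. The letters $c,C$ denote positive constants that depend only on $s,\rho,\kappa,N$. In particular they do not depend on $R$. Radii, scales and times are always finite.

\begin{theorem}[Distance comparison]\label{T:distance}
For $0<\tau\le R$ and all $x,y\in\M$,
\[
d_\tau(x,y)\le d(x,y)\le C\max\big\{d_\tau(x,y),\ \tau^{1-1/s}d_\tau(x,y)^{1/s}\big\}.
\]
\end{theorem}

\begin{theorem}[Volume comparison]\label{T:volume}
For all $x\in\M$ and $r>0$,
\[
\mu(B(x,2r))\le Ce^{Cr/R}\mu(B(x,r)).
\]
If $r\le R$ and $0<t\le1$, then $cV_r(x)\le\mu(B(x,r))\le V_r(x)$ and $\mu(B(x,tr))\ge c\,t^{sN}\mu(B(x,r))$.
\end{theorem}

\begin{theorem}[Gaussian bounds]\label{T:heat}
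For $0<t\le R^2$ and all $x,y\in\M$,
\begin{gather}
\frac{c\,e^{-Cd(x,y)^2/t}}{\mu(B(x,\sqrt t))}\le p_t(x,y)\le\frac{Ce^{-cd(x,y)^2/t}}{\mu(B(x,\sqrt t))},\label{gauss}\\
\sqrt{\Gamma^{(i)}(p_t(\cdot,y))(x)}\le\frac{Ce^{-cd(x,y)^2/t}}{t^{i/2}\mu(B(y,\sqrt t))},\qquad1\le i\le s.\label{grad}
\end{gather}
On every ball $B=B(x,r)$ with $r\le R$ the parabolic Harnack inequality holds with constant $C$, and
\begin{equation}\label{poincare}
\int_B|f-f_B|^2d\mu\le Cr^2\int_B\Gamma(f)\,d\mu,\qquad f\in C^\infty(\M).
\end{equation}
\end{theorem}

The next result is a global form of the sharp estimate of Rothschild and Stein \cite{RS} and Fefferman and Phong \cite{FP}. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and the inner product of $L^2(\mu)$.

\begin{theorem}[Subelliptic estimate]\label{T:sub}
For $0<\tau\le R$ and $u\in\mathcal F$,
\[
\big\|(-L_{Q_{s,\tau}})^{\frac1{2s}}u\big\|^2\le C\big(\tau^2\E(u)+\|u\|^2\big),
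\]
where $C$ depends only on $s,\rho,\kappa$.
\end{theorem}

Theorem \ref{T:geom} follows from Theorem \ref{T:examples}(iii) and Theorems \ref{T:distance}, \ref{T:volume} and \ref{T:heat}, with $\tau=1$.

\begin{corollary}
A H\"ormander system on a compact manifold satisfies $\CD_s$, for some choice of auxiliary forms and parameters, if and only if its step is at most $s$.
\end{corollary}

\begin{proof}
One direction is Theorem \ref{T:examples}(i). If the step at $x$ is $s'>s$, the ball-box theorem \cite{Be} gives points $y\to x$ at which $d(x,y)$ is comparable to $d_\tau(x,y)^{1/s'}$. This is incompatible with Theorem \ref{T:distance}.
\end{proof}

\begin{remark}
The recent preprint \cite[Theorem C]{BY2} shows that doubling up to radius $R$ and the bound \eqref{grad} for $i=1$ imply, quantitatively,
\[
\Gamma(\ln u)\le\alpha\,\partial_t\ln u+C\Big(\frac1t+\frac1{R^2}\Big),\qquad\qquad\sqrt{\Gamma(P_tf)}\le CP_t\sqrt{\Gamma(f)}\quad(t\le R^2),
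\]
where $u$ is any positive solution of the heat equation on $(0,\infty)\times\M$. Combined with that result, our theorems give these Li-Yau and Bakry-\'Emery type inequalities in every step, with $\alpha$ and $C$ depending only on $s,\rho,\kappa,N$. We make no use of this below.
\end{remark}

\section{Bochner inequalities and examples}

One computation covers all the cases of Theorem \ref{T:examples}. For related Bochner formulas, see \cite{BG}, \cite{Hl} and \cite{BY1}.

Let $E=E_1\oplus\dots\oplus E_s$ be an orthogonal sum of Euclidean vector bundles, of total rank $m$, with projections $\pi_i$. Put $E_{\le j}=\bigoplus_{i\le j}E_i$. Let $\nabla$ be a metric connection on $E$ that preserves each $E_i$, and let $\an:E\to T\M$ be a bundle map. We set $\Gamma^{(i)}(f)=\sum(\an(e)f)^2$, the sum being over an orthonormal frame of $E_i$.

All covariant derivatives are taken along $\an$. Thus $\nabla_e$ means $\nabla_{\an(e)}$, and $\mathcal R(e,e')$ is the curvature of $\nabla$ evaluated on $\an(e),\an(e')$. Suppose that a tensor $T:E\otimes E\to E$ satisfies
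\[
\an(T(e,e'))=\an(\nabla_ee'-\nabla_{e'}e)-[\an(e),\an(e')]
\]
for all sections $e,e'$. Define a section $b$ of $E^*$ by $\operatorname{div}_\mu\an(e)=\operatorname{tr}(\nabla e)+b(e)$.

For $r>0$ we give $E$ the metric $|e|_r^2=\sum_ir^{-2i}|\pi_ie|^2$, for which $\nabla$ is still a metric connection. Let $(e_\alpha)$ be a local orthonormal frame for this metric, adapted to the splitting, and let $I_j$ be the set of indices of $E_{\le j}$. Define $Df$ by $\la Df,e\ra_r=\an(e)f$, and let $D_jf$ be its projection on $E_{\le j}$. Then $Q_{j,r}(f)=|D_jf|_r^2$.

\begin{proposition}\label{P:bochner}
Assume that for every $r\le R$, with all norms taken in the metric $|\cdot|_r$:
\begin{enumerate}
\item[(a)] the tensors $T$, $b$, $\nabla T$, $\nabla b$ have norm at most $K$;
\item[(b)] $\sum_{\alpha\in I_i}\la\mathcal R(e_\alpha,D_jf)Df,e_\alpha\ra_r\ge-K|D_jf|_r|Df|_r$ for all $i$, $j$ and $f$;
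\item[(c)] for $j<s$ one has $T(E_1,E_j)\subset E_{\le j+1}$, and $\sum_{e_\alpha\in E_1,\,e_\beta\in E_j}\la T(e_\alpha,e_\beta),v\ra_r^2\ge|v|_r^2$ for all $v\in E_{j+1}$.
\end{enumerate}
Then $\CD_s(\frac14,\kappa,4m,R)$ holds, with $\kappa$ depending only on $m$ and $K$.
\end{proposition}

\begin{proof}
In this proof $C$ depends only on $m$ and $K$. Write $f_\alpha=\la Df,e_\alpha\ra_r$, $f_{\alpha\beta}=\la\nabla_{e_\alpha}Df,e_\beta\ra_r$ and $f_{\alpha\beta\gamma}=\la\nabla^2_{e_\alpha,e_\beta}Df,e_\gamma\ra_r$. With summation over $\gamma$ only, the definitions of $T$ and $\mathcal R$ give
\begin{align}
f_{\alpha\beta}-f_{\beta\alpha}&=-T_{\alpha\beta}^\gamma f_\gamma,\label{skew}\\
f_{\alpha\alpha\beta}-f_{\alpha\beta\alpha}&=-(\nabla_{e_\alpha}T)_{\alpha\beta}^\gamma f_\gamma-T_{\alpha\beta}^\gamma f_{\alpha\gamma},\notag\\
f_{\alpha\beta\alpha}-f_{\beta\alpha\alpha}&=\la\mathcal R(e_\alpha,e_\beta)Df,e_\alpha\ra_r-T_{\alpha\beta}^\gamma f_{\gamma\alpha}.\notag
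\end{align}
We have $L_{Q_i}f=\sum_{\alpha\in I_i}(f_{\alpha\alpha}+b_\alpha f_\alpha)$, and therefore
\[
\Gamma_2[Q_i,Q_j](f)=\sum_{\alpha\in I_i,\,\beta\in I_j}\Big\{f_{\alpha\beta}^2+f_\beta\big(f_{\alpha\alpha\beta}-f_{\beta\alpha\alpha}+b_\alpha(f_{\alpha\beta}-f_{\beta\alpha})-(\nabla_{e_\beta}b)_\alpha f_\alpha\big)\Big\}.
\]
Put $h_{ij}=(\sum_{\alpha\in I_i,\beta\in I_j}f_{\alpha\beta}^2)^{1/2}$, and omit the argument $f$. We insert the three identities, and use \eqref{skew} once more to replace $f_{\gamma\alpha}$ by $f_{\alpha\gamma}$. By (a) and (b),
\begin{equation}\label{B1}
\Gamma_2[Q_i,Q_j]\ge h_{ij}^2-C\sqrt{Q_j}\,\big(h_{is}+\sqrt{Q_s}\big).
\end{equation}
For $j=s$ this gives
\begin{equation}\label{B2}
\Gamma_2[Q_i,Q_s]\ge\tfrac12h_{is}^2-CQ_s .
\end{equation}
Since $(L_{Q_i}f)^2\le2mh_{is}^2+CQ_s$, we obtain \eqref{CD1}.

Let now $j<s$. By \eqref{skew} and (c),
\[
h_{1j}^2+h_{j1}^2\ge\frac12\sum_{e_\alpha\in E_1,\,e_\beta\in E_j}\la T(e_\alpha,e_\beta),\pi_{j+1}Df+D_jf\ra_r^2\ge\frac14Q_{j+1}-CQ_j .
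\]
By \eqref{B1} and \eqref{B2}, the left-hand side of \eqref{CD2} is thus at least
\[
\tfrac14Q_{j+1}+\Big(\frac\nu2h_{1s}^2-C\sqrt{Q_j}\,h_{1s}\Big)+\Big(\frac\sigma2h_{js}^2-C\sqrt{Q_1}\,h_{js}\Big)-C\sqrt{Q_jQ_s}-C(\nu+\sigma)Q_s .
\]
The two brackets are at least $-CQ_j/\nu$ and $-CQ_1/\sigma$, and $\sqrt{Q_jQ_s}\le Q_j/\nu+\nu Q_s$. This proves \eqref{CD2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:examples}]
In passing from $|\cdot|_1$ to $|\cdot|_r$, the component $E_i\otimes E_j\to E_k$ of $T$ is multiplied by $r^{i+j-k}$. More generally, each covariant index in $E_l$ contributes a factor $r^l$. Hence (c) does not depend on $r$. If $T(E_i,E_j)\subset E_{\le i+j}$, then (a) for $r=1$ implies (a) for $r\le1$. If $T(E_i,E_j)\subset E_{i+j}$, $\nabla T=0$ and $b=0$, then (a) holds for all $r$.

(i) and (ii). Let $E_i$ be the trivial bundle with an orthonormal basis $(e_w)$ indexed by the words of length $i$. Let $\nabla$ be the trivial connection, so that (b) holds, and let $\an(e_w)=X_w=[X_{w_1},[\dots,X_{w_i}]]$. We can write $[X_v,X_w]=\sum_uc_{vw}^uX_u$ with smooth coefficients. When $|v|+|w|\le s$, the Jacobi identity lets us take them constant and supported on $|u|=|v|+|w|$. When moreover $|v|=1$, we use the relation $[X_v,X_w]=X_{vw}$. Then $T(e_v,e_w)=-\sum_uc_{vw}^ue_u$ satisfies (c). On a compact manifold (a) holds for $r\le1$. On a Carnot group $b=0$, and we take $c_{vw}^u=0$ when $|v|+|w|>s$, so (a) holds for all $r$.

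(iii). Take $E_i=\V_i$, let $\an$ be the identity, and let $T$ be the torsion. Then $b(X)=\operatorname{tr}T(X,\cdot)$. Since $\nabla$ preserves the layers, $T(\V_i,\V_j)\subset\Ho^{i+j}$, and the component of $T$ in $\V_{i+j}$ is minus that of the bracket. Hence (a) holds for $r\le1$, and (c) is the definition of the metric on $\V_{j+1}$.

The left-hand side of (b) is $\sum_{k\le j,\,l\le i}\Ric(\pi_kDf,\pi_lDf)$. The terms with $k=l$ are controlled by the hypothesis, because $|\cdot|_1\le|\cdot|_r$. Let $Y\in\V_k$ and $Z,e_\alpha\in\V_l$, with $k\ne l$. Both $\la\mathcal R(Y,Z)e_\alpha,e_\alpha\ra_r$ and $\la\mathcal R(Z,e_\alpha)Y,e_\alpha\ra_r$ vanish. So the first Bianchi identity expresses $\la\mathcal R(e_\alpha,Y)Z,e_\alpha\ra_r$ through $T(T(\cdot,\cdot),\cdot)$ and $\nabla T$, and
\[
|\Ric(Y,Z)|\le C(n)\big(|T|_r^2+|\nabla T|_r\big)|Y|_r|Z|_r .
\]
This proves (b). Under the additional hypotheses $b=0$, and the same argument applies to every $r>0$.

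(iv). Let $E_1=\R\partial_x\oplus T\Sigma$ and $E_i=T\Sigma$ for $2\le i\le s$, with the Levi-Civita connection of $\Sigma$ on each copy. Write $v_i$ for the vector $v$ in the $i$-th copy, with $v_{s+1}=0$. Set $\an(\partial_x)=\partial_x$ and $\an(v_i)=\phi_i(x)v$, where $\phi_i=(d/dx)^{i-1}x^{s-1}$. The associated Riemannian metric is a warped product over $\R$, so it is complete. We have $b=0$, and we can take $T(\partial_x,v_i)=-T(v_i,\partial_x)=-v_{i+1}$, the other components being zero. So (a) and (c) hold for all $r$. The left-hand side of (b) equals
\[
\Big(\sum_{l\le i}r^{2l}\phi_l^2\Big)\Big(\sum_{l\le j}r^{2l}\phi_l^2\Big)\Ric_\Sigma(\nabla^\Sigma f,\nabla^\Sigma f)\ge0 .\qedhere
\]
\end{proof}

\section{Subelliptic estimates}

In this section the constants depend only on $s,\rho,\kappa$. We fix $r\le R$ and write
\[
Q_j=Q_{j,r},\qquad A_j=-L_{Q_j},\qquad\E_j(f)=\int_\M Q_j(f)\,d\mu,\qquad\Lambda=A_s,\qquad U_t=P_{r^2t},\qquad\gamma=2^{1-s}.
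\]
Thus $\E_1=r^2\E$, and $U_t$ is the semigroup of $\E_1$. The operator $\Lambda$ is the Laplacian of a complete weighted Riemannian manifold, so it is essentially self-adjoint on $C_0^\infty(\M)$. Let $W\subset\mathcal F$ be its form domain.

For $f\in C_0^\infty(\M)$ we have $\int\Gamma_2[Q_i,Q_j](f)d\mu=\la A_if,A_jf\ra$. Hence \eqref{CD1} and \eqref{CD2} integrate to
\begin{gather}
H_j(f):=\la A_jf,\Lambda f\ra+\kappa\E_s(f)\ge\frac1N\|A_jf\|^2,\label{I1}\\
\rho\,\E_{j+1}(f)\le2\la A_1f,A_jf\ra+\nu H_1(f)+\sigma H_j(f)+\frac\kappa\nu\E_j(f)+\frac\kappa\sigma\E_1(f).\label{I2}
\end{gather}
By \eqref{I1}, each $A_j$ is continuous for the graph norm of $\Lambda$. So $A_j$ extends to $D(\Lambda)$, both inequalities remain true there, and $\la A_jf,h\ra=\E_j(f,h)$ for $f\in D(\Lambda)$ and $h\in W$.

For $a,t>0$, the operator $G=aA_1+t\Lambda$ is also the Laplacian of a complete weighted manifold. On its core $C_0^\infty(\M)$, the inequality $H_1\ge0$ gives $t\|\Lambda f\|\le\|Gf\|+a\kappa\|f\|$. Therefore $D(G)=D(\Lambda)$. The next lemma shows that the resolvent of $G$ transfers energy bounds from one layer to the next.

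\begin{lemma}\label{L:res}
Let $f\in W$, $t>0$, $0<a\le1/(4\kappa)$, and $h=(1+aA_1+t\Lambda)^{-1}f$. Put $m(f)=\E_1(f)+t\E_s(f)$. Then
\begin{align}
\|f-h\|^2&\le a\E_1(f)+t\E_s(f),\label{r0}\\
\E_s(h)&\le(1-2\kappa a)^{-1}\E_s(f)\le2\E_s(f),\label{r1}\\
\E_1(h)+2tH_1(h)&\le\E_1(f)+4\kappa t\E_s(f),\label{r2}\\
t\E_{j+1}(h)&\le C\Big(\frac{t\E_j(f)+t\,m(f)}{a}+a\,m(f)\Big),\qquad j<s.\label{r3}
\end{align}
\end{lemma}

\begin{proof}
We have $h\in D(\Lambda)$ and $Gh=f-h\in W$. For each $i$,
\[
2\la A_ih,Gh\ra=2\E_i(h,f-h)\le\E_i(f)-\E_i(h).
\]
Since $\|f-h\|^2=a\la A_1h,Gh\ra+t\la\Lambda h,Gh\ra$, this gives \eqref{r0}. The same inequality can be written
\begin{equation}\label{energy}
\E_i(h)+2a\la A_ih,A_1h\ra+2t\la A_ih,\Lambda h\ra\le\E_i(f).
\end{equation}
Taking $i=s$ and using $H_1(h)\ge0$, we get \eqref{r1}. Taking $i=1$ and using \eqref{r1}, we get \eqref{r2}.

Finally, apply \eqref{I2} to $h$ with $\nu=\kappa a$ and $\sigma=2t/a$, and multiply by $a$:
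\[
a\rho\,\E_{j+1}(h)\le\Big(\E_j(h)+2a\la A_1h,A_jh\ra+2t\la A_jh,\Lambda h\ra\Big)+2\kappa t\E_s(h)+\frac{\kappa a^2}{2t}\Big(\E_1(h)+2tH_1(h)\Big).
\]
The first bracket is at most $\E_j(f)$ by \eqref{energy}. The other two terms are bounded by \eqref{r1} and \eqref{r2}, and \eqref{r3} follows.
\end{proof}

\begin{lemma}\label{L:sweep}
Let $t_0=\min\{1,(4\kappa)^{-1/\gamma}\}$. There is $C_0\ge1$ such that, for $0<t\le t_0$ and $f\in W$, some function $J_tf\in W$ satisfies
\begin{align*}
\|f-J_tf\|^2&\le C_0\big(t^\gamma\E_1(f)+t\E_s(f)\big),\\
\E_1(J_tf)&\le\E_1(f)+C_0t\E_s(f),\\
t\E_s(J_tf)&\le C_0t^\gamma\big(\E_1(f)+t\E_s(f)\big).
\end{align*}
\end{lemma}

\begin{proof}
Let $a_j=t^{2^{-j}}$, $f_1=f$, and $f_{j+1}=(1+a_jA_1+t\Lambda)^{-1}f_j$ for $j<s$. We take $J_tf=f_s$. For $j<s$ we have $a_j\le t^\gamma\le1/(4\kappa)$, so Lemma \ref{L:res} applies. The first two claims follow from \eqref{r0}, \eqref{r1} and \eqref{r2}, and so does the bound $m(f_j)\le Cm(f)$.

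We show by induction that $t\E_j(f_j)\le Ca_j^2m(f)$. This is clear for $j=1$, since $a_1^2=t$. If it holds for $j$, then \eqref{r3} and $t\le a_j^2$ give
\[
t\E_{j+1}(f_{j+1})\le Ca_jm(f)=Ca_{j+1}^2m(f).
\]
The case $j=s$ is the third claim, because $a_s^2=t^\gamma$.
\end{proof}

The coefficient of $\E_1(f)$ in the second claim is exactly $1$. This is what allows us to apply the lemma arbitrarily many times.

\begin{proposition}\label{P:kohn}
For $0<t\le1$ and $u\in\mathcal F$, one has $\la\min(1,t\Lambda)u,u\ra\le Ct^\gamma\E_1(u)$.
\end{proposition}

\begin{proof}
We may assume that $t\le t_0$ and, by density, that $u\in W$. Fix $n\ge1$ and put $\varepsilon_k=2^{-k}t$. Define $u_n=u$ and $u_{k-1}=J_{\varepsilon_k}u_k$ for $k=n,\dots,1$. Let
\[
y_k=\varepsilon_k\E_s(u_k),\qquad z_k=\E_1(u_k)+C_0y_k .
\]
Lemma \ref{L:sweep} gives $\E_1(u_{k-1})\le z_k$ and $y_{k-1}\le2C_0\varepsilon_k^\gamma z_k$. Hence $z_{k-1}\le(1+2C_0^2\varepsilon_k^\gamma)z_k$. Since $\sum_k\varepsilon_k^\gamma\le C$, it follows that $z_k\le Cz_n$ for all $k$, and that $y_k\le C\varepsilon_k^\gamma z_n$ for $k<n$. By the first claim of the lemma,
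\[
\|\min(1,t\Lambda)^{1/2}u\|\le\|u-u_0\|+\sqrt{y_0}\le C\sum_{k=0}^n(\varepsilon_k^\gamma z_k+y_k)^{1/2}\le C\sqrt{y_n}+Ct^{\gamma/2}\sqrt{z_n}.
\]
As $n\to\infty$, we have $y_n=2^{-n}t\E_s(u)\to0$ and $z_n\to\E_1(u)$.
\end{proof}

The local subellipticity of $L$ has not been used so far. By Proposition \ref{P:kohn}, it is in fact a consequence of Definition \ref{D:CD}.

\begin{proposition}\label{P:smooth}
For $0<t\le1$ and $f\in L^2(\mu)$, one has $U_tf\in W$ and $\E_s(U_tf)\le Ct^{-1/\gamma}\|f\|^2$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{propag}
\E_s(U_tf)\le e^{2\kappa t}\E_s(f),\qquad f\in W .
\end{equation}
Let $a\le1/(4\kappa)$. By \eqref{r1}, the functions $(1+aA_1+\varepsilon\Lambda)^{-1}f$ stay bounded in $W$ as $\varepsilon\to0$. Any weak limit $h\in W$ satisfies $\la h,\varphi\ra+a\E_1(h,\varphi)=\la f,\varphi\ra$ for $\varphi\in C_0^\infty(\M)$. Thus $h=(1-ar^2L)^{-1}f$, and $\E_s(h)\le(1-2\kappa a)^{-1}\E_s(f)$. We iterate this $n$ times with $a=t/n$ and let $n\to\infty$. The lower semicontinuity of $\E_s$ gives \eqref{propag}.

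Let $\Pi_\lambda=\1_{[0,\lambda]}(\Lambda)$. For $\lambda\ge1$ and $\varepsilon>0$, Proposition \ref{P:kohn} and the spectral theorem give, with some $C_1\ge1$,
\[
\|(1-\Pi_\lambda)U_\varepsilon h\|^2\le C_1\lambda^{-\gamma}\E_1(U_\varepsilon h)\le C_1\lambda^{-\gamma}\varepsilon^{-1}\|h\|^2 .
\]
Take $\varepsilon_k=t/(k(k+1))$ and $\lambda_k=(4C_1/\varepsilon_k)^{1/\gamma}$. Starting from $h_0=f\in L^2(\mu)$, define
\[
v_k=\Pi_{\lambda_k}U_{\varepsilon_k}h_{k-1},\qquad h_k=(1-\Pi_{\lambda_k})U_{\varepsilon_k}h_{k-1}.
\]
Then $\|h_k\|\le2^{-k}\|f\|$ and $\E_s(v_k)\le\lambda_k\|h_{k-1}\|^2$. Moreover $U_{t/k}h_{k-1}=U_{t/(k+1)}(v_k+h_k)$, so that $U_tf=\sum_{k\ge1}U_{t/(k+1)}v_k$. By \eqref{propag},
\[
\E_s(U_tf)^{1/2}\le e^\kappa\sum_{k\ge1}\lambda_k^{1/2}2^{1-k}\|f\|\le Ct^{-1/(2\gamma)}\|f\| .\qedhere
\]
\end{proof}

The exponent $\gamma$ is not sharp for $s\ge3$. But the constants are the same at every scale, and this is enough to recover the exponent $1/s$.

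\begin{proof}[Proof of Theorem \ref{T:sub}]
The case $s=1$ is trivial, so let $s\ge2$. Let $\Lambda_\tau=-L_{Q_{s,\tau}}$. Write $u=\sum_{k\ge0}u_k$, where $u_0=\1_{[0,1]}(-\tau^2L)u$ and $u_k=\1_{(4^{k-1},4^k]}(-\tau^2L)u$. With $r=2^{-k}\tau$ we have $u_k=P_{r^2}f_k$, where $\|f_k\|\le e\|u_k\|$. Proposition \ref{P:smooth} at the scale $r$, with $t=1$, and \eqref{trivial} give $\|\Lambda_\tau^{1/2}u_k\|\le C2^{ks}\|u_k\|$. By interpolation, $\|\Lambda_\tau^{1/s}u_k\|\le C4^k\|u_k\|$. For $k\le l$ it follows that
\[
|\la\Lambda_\tau^{1/s}u_k,u_l\ra|\le C2^{k-l}\big(2^k\|u_k\|\big)\big(2^l\|u_l\|\big).
\]
Summing over $k$ and $l$, we find $\|\Lambda_\tau^{1/(2s)}u\|^2\le C\sum_k4^k\|u_k\|^2\le C(\tau^2\E(u)+\|u\|^2)$.
\end{proof}

\section{The heat kernel near the diagonal}

We keep the notation of Section 4, and constants may again depend on $N$. The Riemannian metric with carr\'e du champ $Q_s$ has distance $d_r/r$. By \eqref{CD1} with $j=s$, it satisfies the classical inequality $\CD(-\kappa,N)$. We use two standard consequences. The first is the Bishop-Gromov inequality \cite{Qi},
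\begin{equation}\label{BG}
\mu(B_r(x,br))\le(b/a)^Ne^{Cb}\mu(B_r(x,ar)),\qquad0<a\le b .
\end{equation}
The second is the Li-Yau upper bound (\cite{LY}, \cite{BQ}): for $t\le1$, the kernel of $e^{-t\Lambda}$ at $(y,z)$ is at most $C\mu(B_r(y,r\sqrt t))^{-1/2}\mu(B_r(z,r\sqrt t))^{-1/2}$.

\begin{lemma}\label{L:mean}
Let $0<\varepsilon\le1$. If $v\ge0$ is smooth and $\partial_tv\le r^2Lv$ on $(t-\varepsilon,t]\times B_r(x,r)$, then
\[
v(t,x)\le\frac{C_\varepsilon}{V_r(x)}\int_{t-\varepsilon}^t\int_{B_r(x,r)}v\,d\mu\,dt' ,
\]
where $C_\varepsilon$ depends only on $\varepsilon,s,\rho,\kappa,N$.
\end{lemma}

\begin{proof}
Let $u\in C_0^\infty(B_r(x,r))$ and $0<a\le1$. Proposition \ref{P:kohn}, the Li-Yau bound and \eqref{BG} give
\[
\|u\|^2=\la(1-e^{-a\Lambda})u,u\ra+\la e^{-a\Lambda}u,u\ra\le Ca^\gamma\E_1(u)+Ca^{-N/2}V_r(x)^{-1}\|u\|_{L^1}^2 .
\]
Put $q=2+N/\gamma$. Then, for every $\eta>0$,
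\[
\|u\|^2\le C\eta\big(\E_1(u)+\|u\|^2\big)+C\eta^{-q/2}V_r(x)^{-1}\|u\|_{L^1}^2 .
\]
Optimizing in $\eta$ gives a Nash inequality of dimension $q>2$. By \cite{CKS} it is equivalent to the Sobolev inequality
\[
\|u\|_{L^{2q/(q-2)}}^2\le CV_r(x)^{-2/q}\big(\E_1(u)+\|u\|^2\big),\qquad u\in C_0^\infty(B_r(x,r)).
\]
The lemma is now Moser's $L^1$ mean value inequality for subsolutions, see \cite[Section 5.2]{SC}. Its proof uses only this Sobolev inequality, and Lipschitz cut-off functions $\chi$ between $B_r(x,ar)$ and $B_r(x,br)$ with $Q_1(\chi)\le C(b-a)^{-2}$. Since $Q_1\le Q_s$, functions of $d_r(x,\cdot)$ provide these.
\end{proof}

\begin{proposition}\label{P:diag}
There are $\theta\in(0,1]$ and $\delta\in(0,\frac14]$, depending only on $s,\rho,\kappa,N$, such that for all $r\le R$ and $x\in\M$,
\begin{gather}
|P_{r^2}f(x)|^2+Q_{s,r}(P_{r^2}f)(x)\le\frac{C}{V_r(x)}\|f\|^2,\qquad f\in L^2(\mu),\label{P1}\\
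p_{\theta r^2}(x,y)\ge\frac{c}{V_r(x)}\qquad\text{whenever }d_r(x,y)\le4\delta r.\label{P2}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{CD1} with $j=1$,
\begin{equation}\label{subsol}
(r^2L-\partial_t)\,Q_s(U_tf)=2\Gamma_2[Q_1,Q_s](U_tf)\ge-2\kappa Q_s(U_tf).
\end{equation}
So Lemma \ref{L:mean} applies to $(U_tf)^2+e^{-2\kappa t}Q_s(U_tf)$. We take $\varepsilon=t/2$ and use Proposition \ref{P:smooth} to obtain
\begin{equation}\label{P1t}
|U_tf(x)|^2+Q_s(U_tf)(x)\le C_tV_r(x)^{-1}\|f\|^2,\qquad0<t\le1 .
\end{equation}
For $t=1$ this is \eqref{P1}.

Choose $\varphi\in C_0^\infty(B_r(x,3r))$ with $0\le\varphi\le1$, $\varphi=1$ on $B_r(x,r)$, and $Q_s(\varphi)\le1$. Let $v=1-U_t\varphi$ for $t\ge0$, and $v=0$ for $t<0$. Since $L^k\varphi=0$ on $B_r(x,r)$ for all $k\ge1$, the function $v$ is a smooth nonnegative solution of $\partial_tv=r^2Lv$ on $\R\times B_r(x,r)$. By \eqref{BG},
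\[
\int_{B_r(x,r)}v(t,\cdot)\,d\mu\le V_r(x)^{1/2}\|\varphi-U_t\varphi\|\le\big(V_r(x)\,t\,\E_1(\varphi)\big)^{1/2}\le C\sqrt t\,V_r(x).
\]
Lemma \ref{L:mean} with $\varepsilon=1$ gives $v(t,x)\le Ct^{3/2}$. We fix $\theta\in(0,1]$ so small that $U_{\theta/2}\varphi(x)\ge\frac12$. By the Cauchy-Schwarz inequality,
\[
\tfrac14\le p_{\theta r^2}(x,x)\,\|\varphi\|^2\le C\,p_{\theta r^2}(x,x)V_r(x).
\]
Let $f=p_{\theta r^2/2}(x,\cdot)$. By \eqref{P1t} and duality, $\|f\|^2\le C/V_r(x)$. Since $p_{\theta r^2}(x,\cdot)=U_{\theta/2}f$, a second use of \eqref{P1t}, together with \eqref{BG}, gives $Q_s(p_{\theta r^2}(x,\cdot))\le CV_r(x)^{-2}$ on $B_r(x,r)$. On this ball we therefore have
\[
p_{\theta r^2}(x,y)\ge\frac1{V_r(x)}\Big(c-C\frac{d_r(x,y)}r\Big),
\]
which is \eqref{P2} for $\delta$ small enough.
\end{proof}

\section{Distance comparison and volume doubling}

The lower bound \eqref{P2} holds on a Riemannian ball. We confront it with Davies' upper bound, which only involves $\Gamma$.

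\begin{proposition}\label{P:additive}
For all $r\le R$ and $x,y\in\M$, one has $d(x,y)\le C_2\big(r+d_r(x,y)\big)$, where $C_2\ge1$ depends only on $s,\rho,\kappa,N$.
\end{proposition}

\begin{proof}
Let $u$ be smooth and bounded, with $\Gamma(u)\le1$. Davies' inequality \cite[Section 3.2]{Da} states that $e^{\alpha u}P_te^{-\alpha u}$ has norm at most $e^{\alpha^2t}$ on $L^2(\mu)$. Let $B=B_r(x,2\delta r)$. By \eqref{P2} and \eqref{BG}, we have $p_{\theta r^2}\ge c/\mu(B)$ on $B\times B$. Taking $\alpha=1/r$, we get
\[
\frac c{\mu(B)}\int_B\int_Be^{(u(z)-u(z'))/r}d\mu(z)d\mu(z')\le\big\la\1_B,e^{u/r}P_{\theta r^2}(e^{-u/r}\1_B)\big\ra\le e\,\mu(B).
\]
By symmetry in $z$ and $z'$, the mean of $|u(z)-u(z')|$ over $B\times B$ is at most $Cr$. Hence
\begin{equation}\label{means}
|u_{B'}-u_B|\le Cr\frac{\mu(B)}{\mu(B')}\qquad\text{for every nonempty open set }B'\subset B .
\end{equation}

Let $r_k=2^{-k}r$ and $B^k=B_{r_k}(x,2\delta r_k)$. By \eqref{trivial},
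\[
B_{r_k}(x,2^{1-s}\delta r_k)\subset B^{k+1}\subset B^k\subset B_r(x,2\delta r_k).
\]
So the $B^k$ shrink to $x$, and $\mu(B^k)\le C\mu(B^{k+1})$ by \eqref{BG}. We apply \eqref{means} at each scale $r_k$ and sum over $k$. This yields $|u(x)-u_B|\le Cr$.

Suppose that $d_r(x,y)\le\delta r$. Then $B_r(x,\delta r)$ lies in both $B_r(x,2\delta r)$ and $B_r(y,2\delta r)$, and the three balls have comparable measures. Using \eqref{means} twice more, we find $|u(x)-u(y)|\le Cr$. By \eqref{dist}, $d(x,y)\le Cr$. For general $x$ and $y$, cut a minimizing $d_r$-geodesic into at most $1+d_r(x,y)/(\delta r)$ pieces of length at most $\delta r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:distance}]
If $d_\tau(x,y)\ge\tau$, use Proposition \ref{P:additive} with $r=\tau$. If $0<d_\tau(x,y)<\tau$, define $r<\tau$ by $r^s=\tau^{s-1}d_\tau(x,y)$. Then $d_r(x,y)\le r$ by \eqref{trivial}, so $d(x,y)\le2C_2r$.
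\end{proof}

In particular, $(\M,d)$ is complete, and hence geodesic.

\begin{proof}[Proof of Theorem \ref{T:volume}]
Let $r\le R$ and $0<t\le1$. By \eqref{trivial}, $B_r(x,t^sr)\subset B_{tr}(x,tr)$. Hence, by \eqref{BG},
\begin{equation}\label{Vscale}
V_{tr}(x)\ge c\,t^{sN}V_r(x).
\end{equation}
With $r'=r/(2C_2)$, Proposition \ref{P:additive} gives $B_{r'}(x,r')\subset B(x,r)\subset B_r(x,r)$. Together with \eqref{Vscale}, this proves the last two assertions of the theorem.

For any $r>0$, put $\tau=\min(r,R)$. Then, by \eqref{BG},
\[
\mu(B(x,2r))\le\mu(B_\tau(x,2r))\le Ce^{Cr/\tau}V_\tau(x)\le Ce^{Cr/R}\mu(B(x,r)).\qedhere
\]
\end{proof}

\section{Gaussian bounds and the Poincar\'e inequality}

We now prove Theorem \ref{T:heat}. Given Proposition \ref{P:diag} and Theorem \ref{T:volume}, the methods are classical.

\subsection*{Upper bounds}
We use the wave equation, as in \cite{CGT} and \cite{Si}. Fix $x\in\M$ and $r\le R$, and write $[h]=|h(x)|+Q_{s,r}(h)(x)^{1/2}$. For $t\le1$ we apply \eqref{P1} at the scale $r\sqrt t$, and then \eqref{trivial} and \eqref{Vscale}. For $t\ge1$ we apply \eqref{P1} at the scale $r$. This gives
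\[
[P_{tr^2}f]\le C\big(1+t^{-s/2-sN/4}\big)V_r(x)^{-1/2}\|f\|,\qquad t>0 .
\]
Fix an integer $k>s/2+sN/4$. In the formula
\[
(1-r^2L)^{-k}f=\frac1{(k-1)!}\int_0^\infty t^{k-1}e^{-t}P_{tr^2}f\,dt
\]
the integral therefore converges in $C^1$ on compact sets, and
\begin{equation}\label{embed}
[h]\le CV_r(x)^{-1/2}\|(1-r^2L)^kh\|,\qquad h\in D(L^k).
\end{equation}

We claim that, if $f\in L^2(\mu)$ vanishes on $B(x,\ell r)$, then
\begin{equation}\label{off}
[P_{r^2}f]\le CV_r(x)^{-1/2}e^{-c\ell^2}\|f\| .
\end{equation}
For $\ell\le1$ this is \eqref{P1}, so let $\ell>1$. We have
\[
P_{r^2}=(4\pi)^{-1/2}\int_\R e^{-w^2/4}\cos(wr\sqrt{-L})\,dw ,
\]
and $\cos(w\sqrt{-L})$ moves supports by a distance at most $|w|$, see \cite{Si}. Let $\chi$ be a fixed smooth even function, equal to $0$ on $[-\frac14,\frac14]$ and to $1$ outside $[-\frac12,\frac12]$. Near $x$ we then have $P_{r^2}f=F(r\sqrt{-L})f$, where
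\[
F(\lambda)=(4\pi)^{-1/2}\int_\R\chi(w/\ell)e^{-w^2/4}\cos(w\lambda)\,dw .
\]
Integration by parts gives $(1+\lambda^2)^k|F(\lambda)|\le Ce^{-c\ell^2}$. So \eqref{off} follows from \eqref{embed}.

Now let $y\in\M$, $\ell=d(x,y)/(2r)$ and $f=p_{r^2}(y,\cdot)$. Write $f=f_1+f_2$, where $f_1=f\1_{B(x,\ell r)}$. The balls $B(x,\ell r)$ and $B(y,\ell r)$ are disjoint. Thus \eqref{off} and \eqref{P1} at the point $y$ give, by duality,
\[
\|f_1\|\le CV_r(y)^{-1/2}e^{-c\ell^2},\qquad\|f_2\|\le CV_r(y)^{-1/2}.
\]
We apply \eqref{P1} to $f_1$ and \eqref{off} to $f_2$, and obtain
\[
[p_{2r^2}(\cdot,y)]\le C\big(V_r(x)V_r(y)\big)^{-1/2}e^{-c\ell^2}.
\]
By \eqref{BG} and $d_r\le d$, the ratio $V_r(x)/V_r(y)$ and its inverse are at most $Ce^{C\ell}$. Taking $2r^2=t$ and using Theorem \ref{T:volume}, we get \eqref{grad} and the upper bound in \eqref{gauss}.

\subsection*{Lower bound}
Let $t\le R^2$, and let $n$ be the least integer with $n\ge\max\{1/\theta,\ d(x,y)^2/(\delta^2t)\}$. Put $r=\sqrt{t/(n\theta)}\le R$. Choose equally spaced points $x=x_0,\dots,x_n=y$ on a $d$-geodesic, and let $B^i=B(x_i,\delta\sqrt{t/n})$. Points of consecutive balls are at distance at most $3\delta r$. By \eqref{P2}, \eqref{BG} and Theorem \ref{T:volume}, we have $p_{t/n}\ge c/\mu(B^i)$ on $B^i\times B^{i+1}$. The semigroup property gives $p_t(x,y)\ge c^n/\mu(B^0)$, which implies the lower bound in \eqref{gauss}.

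\subsection*{Poincar\'e and Harnack inequalities}
We invoke the following known result (see \cite{St}, \cite{HS} and \cite[Chapter 5]{SC}; the argument goes back to \cite{KuS} and \cite{Je}). Consider a strongly local regular Dirichlet form whose intrinsic distance is complete and induces the topology. Suppose that doubling holds for radii at most $R$, and that two-sided Gaussian bounds hold for $t\le R^2$. Then the Poincar\'e and parabolic Harnack inequalities hold for radii at most $R$, with constants depending only on those in the hypotheses. All the hypotheses have been verified for $\E$. This gives \eqref{poincare} and completes the proof of Theorem \ref{T:heat}. \qed

\section{Gromov's precompactness theorem}

Fix $s,\rho,\kappa,N,R$ and $D>0$. Let $\mathcal M$ be the class of compact spaces $(\M,d,\mu)$ that satisfy $\CD_s(\rho,\kappa,N,R)$, with $\mu(\M)=1$ and diameter at most $D$.

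The \emph{Cheeger energy} $\mathrm{Ch}$ of a compact metric measure space is the $L^2$ lower semicontinuous envelope of $u\mapsto\int(\lip u)^2d\mu$, defined on Lipschitz functions \cite{AGS}. Here $\lip u(x)$ is the limit, as $\varepsilon\to0$, of the Lipschitz constant of $u$ on $B(x,\varepsilon)$. The first assertion below is the analogue in arbitrary step of the precompactness theorem of \cite{BBGM}. The second is the analogue of the spectral convergence theorem of Cheeger and Colding \cite{CC}.

\begin{theorem}
The class $\mathcal M$ is precompact in the measured Gromov-Hausdorff topology. If $\M_i\in\mathcal M$ converges to $X$, then the Cheeger energy of $X$ is a quadratic form, and for each $k$ the $k$-th eigenvalue of $-L_i$ converges to the $k$-th eigenvalue of this form.
\end{theorem}

If $X$ is a point, the last statement means that the nonzero eigenvalues tend to infinity.

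\begin{proof}
By Theorem \ref{T:volume} the class is uniformly doubling, and hence precompact \cite[Chapter 27]{V}. Let $\M_i\to X$, and embed all the spaces isometrically in one compact metric space. In this proof $\E_i$ denotes the Dirichlet form of $\M_i$, and strong $L^2$ convergence is understood as in \cite{KS}. We prove two facts.
\begin{enumerate}
\item[(i)] Every $u\in L^2(X)$ is a strong limit of functions $u_i$ with $\limsup\E_i(u_i)\le\mathrm{Ch}(u)$.
\item[(ii)] If $\|u_i\|$ is bounded and $\E_i(u_i)\to e_0<\infty$, then a subsequence converges strongly to some $u$ with $\mathrm{Ch}(u)\le e_0$.
\end{enumerate}
They show that $\mathrm{Ch}$ is the $\Gamma$-limit of the quadratic forms $\E_i$, so it is quadratic. They also show that the convergence is compact in the sense of \cite{KS}, which implies the convergence of the eigenvalues.

To prove (i), let $u$ be Lipschitz on $X$. By \cite{DGP}, it has a Lipschitz extension to the ambient space with the same values of $\lip u$ on $X$. On $\M_i$ we have $\Gamma(u)\le(\lip u)^2$ almost everywhere \cite{KZ}. Since $\lip u$ is bounded and upper semicontinuous, $\limsup\E_i(u)\le\int_X(\lip u)^2d\mu$. A diagonal argument gives (i).

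To prove (ii), fix $\tau\le R$ and $\eta\in(0,1)$, and put $r=\eta\tau$ and $t=\eta r^2$. Let $v_i=P_{\tau^2}u_i$ and $w_i=P_tv_i$. By \eqref{P1} and doubling, $v_i^2+Q_{s,\tau}(v_i)\le C_\tau$, with $C_\tau$ independent of $i$. By \eqref{Q}, $\Gamma\le r^{-2}Q_{s,r}\le\Gamma+\eta^2\tau^{-2}Q_{s,\tau}$. So \eqref{subsol} and the maximum principle give, after a change of $C_\tau$,
\[
\Gamma(w_i)\le G_i:=e^{2\kappa\eta}\big(P_t\Gamma(v_i)+C_\tau\eta^2\big).
\]
By \eqref{P1} at the scale $\sqrt t$, the functions $w_i$ and $G_i$ are uniformly bounded and uniformly Lipschitz. Along a subsequence they converge uniformly to functions $w$ and $G$ on $X$. As the $\M_i$ are geodesic spaces, $(\lip w)^2\le G$. Since $\int P_t\Gamma(v_i)d\mu_i=\E_i(v_i)\le\E_i(u_i)$, we conclude that
\[
\mathrm{Ch}(w)\le e^{2\kappa\eta}(e_0+C_\tau\eta^2).
\]
The spectral theorem also gives $\|u_i-w_i\|^2\le2\tau^2\E_i(u_i)$.

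Now choose $\tau_n\to0$ and $\eta_n\to0$ with $C_{\tau_n}\eta_n^2\to0$, and pass to a diagonal subsequence. By the last bound, the corresponding limits $w$ form a Cauchy sequence in $L^2(X)$, and its limit $u$ is the strong limit of the $u_i$. The lower semicontinuity of $\mathrm{Ch}$ gives $\mathrm{Ch}(u)\le e_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Density of Lipschitz functions and equivalence of weak gradients in metric measure spaces}, Rev. Mat. Iberoam. 29 (2013).

\bibitem{BQ} D. Bakry, Z. Qian, \emph{Harnack inequalities on a manifold with positive or negative Ricci curvature}, Rev. Mat. Iberoam. 15 (1999).

\bibitem{BR} D. Barilari, L. Rizzi, \emph{Bakry-\'Emery curvature and model spaces in sub-Riemannian geometry}, Math. Ann. 377 (2020).

\bibitem{BBG} F. Baudoin, M. Bonnefont, N. Garofalo, \emph{A sub-Riemannian curvature-dimension inequality, volume doubling property and the Poincar\'e inequality}, Math. Ann. 358 (2014).

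\bibitem{BBGM} F. Baudoin, M. Bonnefont, N. Garofalo, I. H. Munive, \emph{Volume and distance comparison theorems for sub-Riemannian manifolds}, J. Funct. Anal. 267 (2014).

\bibitem{BG} F. Baudoin, N. Garofalo, \emph{Curvature-dimension inequalities and Ricci lower bounds for sub-Riemannian manifolds with transverse symmetries}, J. Eur. Math. Soc. 19 (2017).

\bibitem{BW} F. Baudoin, J. Wang, \emph{Curvature dimension inequalities and subelliptic heat kernel gradient bounds on contact manifolds}, Potential Anal. 40 (2014).

\bibitem{BY1} F. Baudoin, G. Yang, \emph{Sub-Laplacian generalized curvature dimension inequalities on Riemannian foliations}, arXiv:2601.02035.

\bibitem{BY2} F. Baudoin, G. Yang, \emph{Li-Yau inequalities on Dirichlet spaces}, arXiv:2612.09973.

\bibitem{Be} A. Bella\"iche, \emph{The tangent space in sub-Riemannian geometry}, in Sub-Riemannian Geometry, Progr. Math. 144, Birkh\"auser, 1996.

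\bibitem{BoR} S. Borza, L. Rizzi, \emph{Measure contraction properties for sub-Riemannian structures beyond step 2}, preprint, 2025.

\bibitem{CKS} E. Carlen, S. Kusuoka, D. Stroock, \emph{Upper bounds for symmetric Markov transition functions}, Ann. Inst. H. Poincar\'e Probab. Statist. 23 (1987).

\bibitem{CCL} D.-C. Chang, S.-C. Chang, C. Lin, \emph{On Li-Yau gradient estimate for sum of squares of vector fields up to higher step}, arXiv:1602.01531.

\bibitem{CC} J. Cheeger, T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. III}, J. Differential Geom. 54 (2000).

\bibitem{CGT} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

\bibitem{Da} E. B. Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge Univ. Press, 1989.

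\bibitem{DGP} S. Di Marino, N. Gigli, A. Pratelli, \emph{Global Lipschitz extension preserving local constants}, Rend. Lincei Mat. Appl. 31 (2020).

\bibitem{FP} C. Fefferman, D. H. Phong, \emph{Subelliptic eigenvalue problems}, in Conference on Harmonic Analysis in Honor of Antoni Zygmund, Wadsworth, 1983.

\bibitem{FL} Q. Feng, W. Li, \emph{Sub-Riemannian Ricci curvature via generalized Gamma $z$ calculus}, arXiv:2004.01863.

\bibitem{GT} E. Grong, A. Thalmaier, \emph{Curvature-dimension inequalities on sub-Riemannian manifolds obtained from Riemannian foliations: part II}, Math. Z. 282 (2016); arXiv:1408.6872.

\bibitem{HS} W. Hebisch, L. Saloff-Coste, \emph{On the relation between elliptic and parabolic Harnack inequalities}, Ann. Inst. Fourier 51 (2001).

\bibitem{Hl} R. K. Hladky, \emph{Connections and curvature in sub-Riemannian geometry}, Houston J. Math. 38 (2012).

\bibitem{Je} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. 53 (1986).

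\bibitem{JSC} D. Jerison, A. S\'anchez-Calle, \emph{Subelliptic, second order differential operators}, in Complex Analysis III, Lecture Notes in Math. 1277, Springer, 1987.

\bibitem{Ko} J. J. Kohn, \emph{Pseudo-differential operators and hypoellipticity}, Proc. Sympos. Pure Math. 23 (1973).

\bibitem{KZ} P. Koskela, Y. Zhou, \emph{Geometry and analysis of Dirichlet forms}, Adv. Math. 231 (2012).

\bibitem{KuS} S. Kusuoka, D. Stroock, \emph{Applications of the Malliavin calculus. III}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 34 (1987).

\bibitem{KS} K. Kuwae, T. Shioya, \emph{Convergence of spectral structures: a functional analytic theory and its applications to spectral geometry}, Comm. Anal. Geom. 11 (2003).

\bibitem{LY} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem{MM} A. Montanari, D. Morbidelli, \emph{Step-$s$ involutive families of vector fields, their orbits and the Poincar\'e inequality}, J. Math. Pures Appl. 99 (2013).

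\bibitem{NSW} A. Nagel, E. M. Stein, S. Wainger, \emph{Balls and metrics defined by vector fields. I. Basic properties}, Acta Math. 155 (1985).

\bibitem{Qi} Z. Qian, \emph{Estimates for weighted volumes and applications}, Quart. J. Math. Oxford 48 (1997).

\bibitem{RZ} L. Rizzi, Y. Zhang, \emph{A two-step ideal sub-Riemannian structure with no measure contraction properties}, arXiv:2609.29698.

\bibitem{RS} L. P. Rothschild, E. M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. 137 (1976).

\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-Type Inequalities}, Cambridge Univ. Press, 2002.

\bibitem{Si} A. Sikora, \emph{Riesz transform, Gaussian bounds and the method of wave equation}, Math. Z. 247 (2004).

\bibitem{Str} B. Street, \emph{Multi-parameter Carnot-Carath\'eodory balls and the theorem of Frobenius}, Rev. Mat. Iberoam. 27 (2011).

\bibitem{St} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces. III. The parabolic Harnack inequality}, J. Math. Pures Appl. 75 (1996).

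\bibitem{V} C. Villani, \emph{Optimal Transport, Old and New}, Springer, 2009.

\bibitem{W} F.-Y. Wang, \emph{Generalized curvature condition for subelliptic diffusion processes}, preprint, 2012.

\end{thebibliography}
\end{document}
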